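# All bounded-degree spanning trees appear with the Hamilton path, in random graphs and random intersection graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for every fixed $\Delta$, with high probability the first graph in the random graph process that has a Hamilton path contains every spanning tree of maximum degree at most $\Delta$. This was conjectured by Glebov, Johannsen and Krivelevich. It implies that $\log n/n$ is the sharp threshold for containing all these trees. We prove the result for every inhomogeneous random intersection graph, with no restriction on the parameters. In the same generality we obtain the hitting times for connectivity, perfect matchings and Hamilton cycles.

## 1. Introduction

Let $K_1,K_2,\dots$ be a finite or infinite sequence of independent random subsets of $[n]$, each with a permutation-invariant distribution. The distributions may depend on $n$ and $i$ in any way. Let $G_t$ be the graph on $[n]$ in which two vertices are adjacent if they lie in a common $K_i$ with $i\le t$. We call $(G_t)$ a *random intersection process*. There are two main examples.

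* If $K_i$ contains each vertex independently with probability $p_i$, then $G_m$ is the inhomogeneous random intersection graph $\mathcal G(n,m,\overline p)$. Equal $p_i$ give the model of Karoński, Scheinerman and Singer-Cohen [11].
* If each $K_i$ is a uniformly random pair, then the distinct graphs $G_t$ form the Erdős–Rényi random graph process.

A basic question in both settings is which spanning subgraphs appear as soon as the vertex degrees permit. Write $\mathcal T(n,\Delta)$ for the family of $n$-vertex trees of maximum degree at most $\Delta$. Call a graph *universal* if it contains all of them. We abbreviate "with probability $1-o(1)$" to *whp*.

### Previous results

Rybarczyk [14] used couplings to find sharp thresholds for $k$-connectivity, perfect matchings and Hamilton cycles in $\mathcal G(n,m,\overline p)$. She assumes $\max p_i=o(1/\log n)$, and some of her lower bounds need a further hypothesis. Bergman and Leskelä [2] studied connectivity for general size distributions.

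For general bounded-degree trees the sharp threshold was open even in $G(n,p)$. Hefetz, Krivelevich and Szabó [9] showed that $p=(1+\varepsilon)\log n/n$ suffices for a tree with linearly many leaves or with a bare path of linear length. (A path is *bare* if its interior vertices have degree 2.) Glebov, Johannsen and Krivelevich [7] proved hitting-time results for those two classes. Montgomery [12] found the sharp threshold for combs and related trees.

Montgomery [13] then proved a conjecture of Kahn by showing that $G(n,C(\Delta)\log n/n)$ is whp universal. The best previous bound, due to Cohen Antonir, Lichev and Zhukovskii [4], replaces $C(\Delta)$ by a large absolute constant. Both papers predict that $1+o(1)$ suffices. Glebov, Johannsen and Krivelevich made the stronger conjecture that the random graph process is whp universal as soon as it has a Hamilton path; see [7] and [13, Section 1].

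### New results

**Theorem 1.** Fix $\Delta\ge2$. In any random intersection process, whp the following hold for all $t$ simultaneously. The error probability tends to zero uniformly over the distributions of the $K_i$.

1. If $G_t$ has no isolated vertex and at most two vertices of degree 1, then it contains every tree in $\mathcal T(n,\Delta)$.
2. If $G_t$ has no isolated vertex, then it contains every tree in $\mathcal T(n,\Delta)$ with at least $n/\log n$ leaves.
3. If $G_t$ has minimum degree at least 2, then it has a Hamilton cycle.

The degree condition in part 1 is necessary for a Hamilton path, so all three parts give exact hitting times. Part 2 also gives the hitting times for connectivity and, for even $n$, for a perfect matching. For the latter, use a path with a leaf attached to each vertex.

**Corollary 2.** Fix $\Delta\ge 2$.

1. The conjecture of Glebov, Johannsen and Krivelevich holds.
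2. If $np=\log n+\log\log n+x$ with $x$ fixed, then
$$\Pr(G(n,p)\text{ is universal})\to e^{-e^{-x}}\left(1+e^{-x}+\tfrac12e^{-2x}\right).$$
3. Suppose $\max p_i=o(1/\log n)$, and put $\sigma=\sum_i p_i(1-(1-p_i)^{n-1})$. If $\sigma-\log n-\log\log n\to\infty$, then $\mathcal G(n,m,\overline p)$ is whp universal. If $\sigma-\log n\to-\infty$, then whp it has no spanning tree.

For part 2, note that $G(n,p)$ is the process of random pairs at an independent Poisson time. At this density it whp has no isolated vertex, and its number of vertices of degree 1 is asymptotically Poisson with mean $e^{-x}$ [3, Chapter 3]. For part 3, Theorems 4 and 2 of [14] state that the graph is whp Hamiltonian in the first case and whp disconnected in the second.

### Method

As in [13], we embed most of the tree so that the uncovered vertices lie in a prescribed set. We then absorb them with leaves or with bare paths. Leaves can absorb a set comparable in size to their number, and bare paths are flexible once they are longer than about $\log n$. A typical set of fewer than $n/\log n$ vertices is too sparse to embed in. So trees with about $n/\log n$ leaves are the critical case.

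Two new ingredients make the two methods overlap by a power of $\log n$.

* The random graph contains a chain of specially chosen expanders whose sizes decrease to $n/(\log n)^{1+a}$, for some $a>0$ (Section 6.2). We push the uncovered vertices down this chain.
* A recursive construction absorbs a subset of any prescribed set of that size, using paths of length only $(\log n)^{1+a/4}$ (Lemma 10).

Several ideas are borrowed. Lemma 4 is a form of the extension and rollback method [5, 6, 7, 8, 13], and Lemma 6 adapts a covering lemma of [7, 13]. Robust matchings, sparse connecting reservoirs and absorbers spread over several paths appear in [13]. Undoing an unknown permutation with a network is an idea of [10]. Passing down a chain of sets is iterative absorption [1], and the coupon-collector coupling comes from [14]. We prove all the versions we need.

**Notation.** Put
$$L=\log n,\qquad D=10^{12}\Delta^{20},\qquad m_*=\lceil n(\log L)^2/L\rceil .$$
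Throughout, $n$ is large in terms of all constants. The length of a path is its number of edges.

## 2. Growing subgraphs

For a set $S$ of vertices in a graph $\Gamma$, let $N(S)$ be the set of vertices with a neighbour in $S$. It may meet $S$. The graph is *$m$-joined* if there is an edge between any two disjoint $m$-sets. In that case,
$$|S|\ge m\quad\Longrightarrow\quad |V(\Gamma)\setminus(S\cup N(S))|<m. \tag{1}$$
A set $A$ *$(d,m)$-expands into* $W$ if $|N(S)\cap W|\ge d|S|$ for all $S\subseteq A$ with $|S|\le2m$.

**Lemma 3.** Let $\Gamma$ be $m$-joined, let $k\le2$, and let $A_1,\dots,A_k$ be vertex sets of size at least $(3d+7)m$. There is a set $C$ with $|C|<km$ such that $V(\Gamma)\setminus C$ $(d,m)$-expands into each $A_i\setminus C$.

*Proof.* Choose sets $C_1,\dots,C_k$ of size at most $3m$, with union $C$, such that $|N(C_i)\cap(A_i\setminus C)|\le d|C_i|$ for all $i$ and $\sum|C_i|$ is maximal. If $|C_i|\ge m$, then (1) gives $|N(C_i)\cap(A_i\setminus C)|>|A_i|-7m\ge d|C_i|$. So every $|C_i|<m$. A set violating expansion into $A_i\setminus C$ could be added to $C_i$, contradicting maximality. ∎

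A *state* in an $m$-joined graph consists of a set $W$ of *free* vertices and a *capacity* $c(v)\in\{0,\dots,D\}$ for each vertex, with $c=D$ on $W$. It is *good* if
$$f(S):=|N(S)\cap W|-\sum_{v\in S}c(v)\ge0\qquad\text{whenever }|S|\le2m.$$
The next lemma holds with any integer at least 2 in place of $D$.

**Lemma 4.** Each of the following operations can be carried out on a good state and leaves it good.

* **Extension.** Suppose $|W|\ge(2D+3)m$, $v\notin W$ and $c(v)\ge1$. Remove a suitable neighbour of $v$ from $W$, and lower $c(v)$ by one.
* **Rollback.** Suppose $v,w\notin W$ are adjacent, $c(w)=D$ and $c(v)<D$. Return $w$ to $W$, and raise $c(v)$ by one.
* **Connection.** Let $0\le r\le\lceil\log_2m\rceil$ and $k\ge2r+3$. Suppose $A,A'$ are disjoint sets outside $W$, each with at least $m/2^r$ vertices, all of positive capacity. Suppose $|W|\ge(2D+15)m+k\lceil m/2^r\rceil$. Find a suitable $A$–$A'$ path of length $k$ with interior in $W$, remove its interior from $W$, and lower each capacity on the path by at most one.

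*Proof.* For extension, call $S$ *tight* if $|S|\le2m$ and $f(S)=0$. By (1), tight sets have fewer than $m$ vertices. Since $f$ is submodular, a union of two tight sets is tight. Hence the union $S_0$ of all tight sets avoiding $v$ is tight. As $f(S_0\cup\{v\})\ge0$, the vertex $v$ has a neighbour $w\in W\setminus N(S_0)$. Remove this $w$. The value of $f$ is unchanged on sets containing $v$ and on tight sets avoiding $v$. On other sets it falls by at most one.

Rollback does not decrease $f$ on any set.

We can therefore *grow* trees by repeated extension, and roll back their pendant parts leaf by leaf. For connection, choose $\lceil m/2^r\rceil$ vertices in each of $A,A'$. From each chosen vertex of $A$, grow an edge followed by a complete binary tree of depth $r$. Do the same from $A'$, with a path of length $k-2r-2$ in place of the edge. This takes at most $12m+k\lceil m/2^r\rceil$ vertices. Each family of trees has at least $m$ leaves, so some edge joins leaves of the two families. Keep the resulting path and roll back everything else. ∎

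## 3. Threading a forest through prescribed vertices

Let $F$ be a rooted forest with at most $n$ vertices. A vertex set $E$ is *initial* if it contains all roots and is closed under taking parents. Its *boundary* $\partial E$ is the set of vertices outside $E$ with a parent in $E$.

**Lemma 5.** Suppose each vertex has at most $\Delta$ children. The vertices outside an initial set $E$ can be added one at a time so that every intermediate set $E'$ is initial and satisfies $|\partial E'|\le|\partial E|+\Delta(1+\log_2n)$.

*Proof.* Traverse the components of $F-E$ in turn, depth first, always visiting a child with the largest subtree last. Consider a boundary vertex not in $\partial E$. Its parent is either the current vertex or an ancestor at which the current path enters a child that is not last. At each such ancestor the subtree size at least halves, so there are at most $\log_2 n$ of them. ∎

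A *slot* is a subtree of $F$ with an *entrance* and an *exit*, of one of three shapes:

* a single vertex, which is both entrance and exit;
* a vertex together with one childless child, the parent being both entrance and exit;
* a descending path of a given length $h$, in which every vertex but the last has exactly one child; the entrance is its first vertex and the exit is its last.

For the first two shapes, a *port* is a vertex $x=y$ of the host graph $G$. For the third it is a pair $(x,y)$ of distinct vertices. To *fill* a slot with a port is to map the entrance to $x$ and the exit to $y$, and to *postpone* the other vertices of the slot.

A *partial embedding* of an initial set may fill some disjoint slots contained in that set. It maps the vertices that are not postponed injectively into $G$, and it preserves every edge not inside a filled slot.

**Lemma 6.** There is $\kappa=\kappa(\Delta)$ with the following property. Let $\Gamma\subseteq G$ be $m$-joined, where $m\le n$, with a good state $(W,c)$. Let $F$ have maximum degree at most $\Delta$. Suppose that:

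* an initial set $E$ with $|\partial E|\le n^{1/10}$ is partially embedded in $G-W$;
* every vertex of $E$ with children outside $E$ has an image in $\Gamma$ whose capacity is at least the number of those children;
* there are $q$ disjoint ports in $\Gamma$, avoiding $W$ and the image of $E$, whose vertices have capacity at least $\Delta$;
* $F-E$ contains at least $\kappa(q+\sqrt{qm})+\sqrt n$ given disjoint slots of one shape, suited to these ports;
* $|W|\ge|F-E|+\kappa(q+m)$.

Then the partial embedding extends to $F$ so that every port fills one of these slots and all other new images are taken from $W$. The state remains good. Only new images leave $W$, and each vertex loses at most one unit of capacity per newly embedded edge at it.

*Proof.* We may assume $q\ge1$. Let $r_0$ and $r_1$ be the least non-negative integers with $qD^{r_0}\ge m$ and $D^{r_1}\ge m$. We work in rounds $r=r_0,\dots,r_1$. Put $q_{r_0}=q$, and $q_r=m/D^{r-1}$ for $r>r_0$. Then
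$$q_r\ge1,\qquad m\le q_rD^r\le q+Dm.$$
Round $r$ starts with at most $q_r$ unused ports and will end with fewer than $m/D^r$. In particular, none remains after round $r_1$.

Round $r$ consumes
$$n_r=\left\lceil 2n^{1/10}\Delta^{2r+3}+6q_r\Delta^{4r+7}\right\rceil$$
slots. Since $D\ge\Delta^{20}$, the first terms sum to $O(n^{1/5}L)$. Since $q_r\le qD^{r_0+1-r}$ and $D^{r_0}\le1+Dm/q$, the second terms sum to $O(qD^{r_0/5})=O(q+\sqrt{qm})$. So there are enough slots.

*Selecting slots.* Let $E$ now denote the current initial set, and put $\rho=2r+3$. Apply Lemma 5 with the slots contracted. This gives an initial set $E'\supseteq E$ that contains exactly $n_r$ new slots and splits none. Over all $O(L)$ rounds the boundary stays below $2n^{1/10}$.

Keep only those new slots whose entrance has an ancestor at distance $\rho$ lying outside $E$. This discards at most $|\partial E|\Delta^\rho$ slots. A path can leave a slot only at its entrance or exit, so each slot is within distance $2\rho$ of at most $2\Delta^{2\rho+1}$ others. We can therefore select at least $2q_r$ slots at pairwise distance greater than $2\rho$. The *approach* of a selected slot is the descending path of length $\rho$ ending at its entrance. The selected slots, each taken with its approach, are pairwise disjoint.

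*Embedding.* A *probe* at $v$ is an edge from $v$ followed by a complete $D$-ary tree of depth $r$. It has $D^r$ leaves and at most $2D^r$ new vertices. Grow a probe at the vertex $x$ of every unused port. Then embed $E'\setminus E$ by extension, parents first.

Whenever the top vertex of an approach has just been embedded and at least $m/D^r$ ports are unused, make an *attempt*: grow a probe at its image.

* Suppose a leaf of this probe is adjacent to a leaf of the probe of an unused port. This gives a path of length $\rho$ to the port. Embed the approach along it, fill the slot, and roll back the rest of both probes.
* Otherwise the attempt *fails*. Keep the probe and continue by ordinary extension.

Just after a failure, the probes of unused ports have at least $m$ leaves in total. None of these is adjacent to a leaf of a failed probe. As $\Gamma$ is $m$-joined, there are fewer than $m/D^r\le q_r$ failures. There are at most $q_r$ successes. So some selected slot is never attempted, which means that fewer than $m/D^r$ ports remain unused. End the round by rolling back all remaining probes.

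At most $3q_r$ probes exist at once, and they occupy at most $6(q+Dm)$ vertices. Thus there is always room to extend if $\kappa$ is large. After the last round, embed the rest of $F$ by extension. ∎

## 4. Frames and absorbers

An *$(\varepsilon,a)$-frame* in an $n$-vertex graph $G$ is a partition
$$V(G)=B\cup X\cup U_1\cup\dots\cup U_{s+1},\qquad 1\le s\le2\log L,$$
together with positive integers $m_1,\dots,m_s$ and $m_{s+1}=m_*$, such that the following hold.

* **(F1)** For some $p>0$, some spanning subgraph $G'$ satisfies $e_{G'}(S,S')\ge p|S||S'|/2$ for all disjoint $S,S'$ of size at least $m_*$, and $e_{G'}(S)\le p|S|^2$ for all $S$ of size at least $m_*$. In particular, $G$ is $m_*$-joined.
* **(F2)** $|U_{s+1}|\ge(1-\varepsilon)n$, and $V(G)\setminus B$ $(D,m_*)$-expands into $U_{s+1}$.
* **(F3)** For $i\le s$, the graph $G[U_i\cup U_{i+1}]$ is $m_i$-joined, and its vertex set $(D,m_i)$-expands into $U_i$. Moreover $m_i,m_{i+1}\le\varepsilon|U_i|$, $|U_i|\ge n/L^2$, and $|U_1|\le n/L^{1+a}$.
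* **(F4)** $|B|\le n/L^2$, and $B$ is partitioned into $B_1$ and $B_2$. Each vertex of $B_k$ has $k$ designated neighbours in $X$, called *private*. All private neighbours are distinct.

**Proposition 7.** Let $\varepsilon>0$ be sufficiently small in terms of $\Delta$, and fix $a\in(0,1)$. For large $n$, a graph with an $(\varepsilon,a)$-frame contains:

* every tree in $\mathcal T(n,\Delta)$ with at least $n/L^{1+a/3}$ leaves;
* every tree in $\mathcal T(n,\Delta)$, if $|B_1|\le2$;
* a Hamilton cycle, if $B_1=\emptyset$.

This section builds the absorbers, and Section 5 proves the proposition.

We work in $G$ with $m=m_*$. Start from the state $W=U_{s+1}$, with $c=0$ on $B$ and $c=D$ elsewhere. It is good by (F2). The constructions below occupy $o(n)$ vertices at all times, so Lemma 4 always has enough room. Define the odd integers
$$j=2\lceil10\log_2L\rceil+3,\qquad \ell=2\lceil\log_2n\rceil+3.$$
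Among vertices outside $W$ of positive capacity, Lemma 4 provides:

* *short connections*, of any length in $[j,2j]$, between any two disjoint sets of size at least $n/L^{10}$;
* *long connections*, of any length in $[\ell,2\ell]$, between any two vertices.

To obtain *fresh vertices*, we keep growing one path from a vertex of $U_1$ and ignore its edges.

In this section, a vertex loses at most $D/10$ units of capacity as a branch vertex in Lemma 8. It loses at most $2(D/10+1)$ as an end of the legs in Lemma 10, and at most 10 in all other ways. So capacities outside $B$ stay above $D/2$. Some vertices taken from $W$ end up with no role; Section 5 covers them.

### 4.1 A sparse expander

**Lemma 8.** Let $k$ be an integer with $n/L^8\le k\le n/\sqrt L$. Taking $O(kj)$ vertices from $W$, we can build a subdivision of a $k$-joined graph $H$ with $1000k$ vertices and maximum degree at most $D/10$. Every edge of $H$ is replaced by a path of length $j$.

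*Proof.* Take $1000k$ fresh vertices as branch vertices. We add edges to $H$ one at a time, for at most $2\cdot10^{10}k$ steps. Call a branch vertex *full* if its degree is $D/10$. At most $k/2$ vertices are ever full. Call a pair of disjoint $k$-sets of branch vertices *bad* if no edge of $H$ joins them yet.

Put $b=\lceil2m_*/k\rceil\le 2^{(j-3)/2}$. In one step, grow from each branch vertex an edge followed by part of a binary tree, with exactly $b$ leaves, all at distance $(j-1)/2$ from the branch vertex. This occupies $O(kbj)=o(n)$ vertices.

By (F1), the leaves span at most $p(1000kb)^2$ edges of $G'$. For each bad pair, at least $p(kb)^2/8$ of these edges join leaves belonging to non-full vertices on opposite sides of the pair. By averaging, one edge does so for at least a $10^{-7}$ fraction of the bad pairs. Keep the path of length $j$ through this edge, add the corresponding edge to $H$, and roll back the rest of the trees.

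Initially there are at most $3^{1000k}<e^{2000k}$ bad pairs. So none remains after at most $2\cdot10^{10}k$ steps. ∎

### 4.2 Absorbing with a matching

**Lemma 9.** Let $R$ be disjoint from $W\cup B$, with $n/L^8\le|R|\le n/\sqrt L$, and let $0\le r\le|R|$. Taking $O(|R|j)$ vertices from $W$, we can find among them disjoint sets $P,Y$ with the following property. There is a bipartite graph $J\subseteq G$ between $P$ and $Y\cup R$, of maximum degree at most $D/10+1$, that has a perfect matching between $P$ and $Y\cup R'$ for every $r$-set $R'\subseteq R$.

*Proof.* Apply Lemma 8 with $k=|R|$. In $H$, apply Lemma 3 with $d=1$ to two disjoint sets $A_1,A_2$ of size $10k$. Choose disjoint sets $P_0\supseteq A_1\setminus C$, $Y_0\supseteq A_2\setminus C$ and $R_0$ in $V(H)\setminus C$, of sizes $10k+r$, $10k$ and $k$ respectively.

For every $r$-set $R_0'\subseteq R_0$, the graph $H$ has a perfect matching between $P_0$ and $Y_0\cup R_0'$. Otherwise Hall's theorem gives subsets of the two sides, with no edge between them, of total size greater than $10k+r$. One of them has size less than $k$, since $H$ is $k$-joined. By expansion, its neighbourhood on the other side is at least as large as itself. This bounds the total size by $10k+r$, a contradiction.

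Take the subdivided edges between $P_0$ and $Y_0\cup R_0$. They have odd length, so they form a bipartite graph with the same matching property.

Next join $R$ bijectively to $R_0$ by disjoint paths of even length. Use short connections of length $j+1$ until fewer than $n/L^{10}$ vertices remain on each side, and then long connections of length $\ell+1$. This takes $O(kj)$ vertices.

Let $J$ be the resulting bipartite graph. Let $P$ be the side containing $P_0$, and let $Y\cup R$ be the other side. Given $R'$, consider the path from $v\in R$ to $v_0\in R_0$. If $v\in R'$, match all its vertices except $v_0$ along the path. Otherwise match all except $v$. Exactly $r$ vertices of $R_0$ remain, and the matching above completes the proof. ∎

### 4.3 Absorbing with paths

Put $h=\lceil L^{1+a/4}\rceil$. An *$(R,r)$-absorber* consists of a set $A$ disjoint from $R$, disjoint pairs $(x_i,y_i)$ of vertices of $A$, and lengths $h_i\le h$, with the following property:

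> For every $r$-set $R'\subseteq R$, the set $A\cup R'$ can be partitioned into paths of $G$, the $i$th of which joins $x_i$ to $y_i$ and has length $h_i$.

The pairs and the lengths do not depend on $R'$.

**Lemma 10.** Let $R$ be disjoint from $W\cup B$, with $n/L^5\le|R|\le n/L$, and let $0\le r\le|R|$. Taking $o(n)$ vertices from $W$, we can build on some of them an $(R,r)$-absorber with $o(n/L^2)$ pairs.

*Proof.* We treat small $R$ directly, and reduce larger $R$ to smaller sets.

**Base case: $|R|\le n/L^4$.** Apply Lemma 9. For each vertex of $P$, with $J$-neighbours $f_1,\dots,f_d$, we build a *selector*. This is a system of pairs with fixed path lengths, whose paths can cover the selector together with any one chosen $f_i$.

Write $\ell=2g+1$, and take fresh vertices $z^+,z^-$. For each $i\le d$ and each sign, make a long connection
$$f_i\,u^\pm_{i1}\,v^\pm_{i1}\,u^\pm_{i2}\,v^\pm_{i2}\cdots u^\pm_{ig}\,v^\pm_{ig}\,z^\pm,$$
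called a *leg*. Join $v^+_{ik}$ to $v^-_{ik}$ by a path of length $\ell$, called *rung* $(i,k)$. Consider the pairs $(u^+_{ik},u^-_{ik})$ and $(z^+,z^-)$. To select $f_i$:

* route $(u^+_{i1},u^-_{i1})$ through $f_i$;
* route $(u^+_{ik},u^-_{ik})$ through rung $(i,k-1)$ for $k\ge2$;
* route $(z^+,z^-)$ through rung $(i,g)$;
* for $i'\ne i$, route every $(u^+_{i'k},u^-_{i'k})$ through rung $(i',k)$.

Every rung is used once. The path through $f_i$ has length 2, and all the others have length $\ell+2$.

To make the lengths independent of $i$, join $u^-_{i1}$ to $u^+_{i+1,1}$ by a path of length $\ell$ for every $i<d$. Replace the $d$ pairs $(u^+_{i1},u^-_{i1})$ by the single pair $(u^+_{11},u^-_{d1})$. Its path always has length $2+(d-1)(2\ell+2)\le h$.

Let $A$ consist of $Y$ and the new vertices of all the selectors. Given $R'$, let each selector choose the vertex assigned to it by the matching of Lemma 9. This gives an absorber with $O(|R|jL)=o(n/L^2)$ pairs. It takes $O(|R|jL^2)=o(n)$ vertices.

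**Reduction: $|R|>n/L^4$.** We first cover $R'$ by a small number of paths whose ends are paired in an uncontrolled way. A small network then corrects the pairing and the lengths. The unused part of the network is absorbed recursively.

*Step 1: balancing.* Put $\tau=\lceil L^{1+a/8}\rceil$, $b=\lceil|R|/\tau\rceil$ and $z=\lceil2b/\tau\rceil$. Note that $b\ge n/L^6$. Split $R$ into nearly equal parts $R_1,\dots,R_\tau$, and fix integers $0\le r_i\le|R_i|$ with sum $r$. For each two-element set $\{i,k\}\subseteq[\tau]$, take a set $Z_{ik}=Z_{ki}$ of $2z$ fresh vertices. Let $Z$ be their union, and put
$$S_i=R_i\cup\bigcup_{k\ne i}Z_{ik},\qquad r_i^+=r_i+(\tau-1)z.$$
Then $|S_i|=\Theta(b)$.

We claim that, for every $r$-set $R'\subseteq R$, the set $R'\cup Z$ can be partitioned into sets $S_i'\subseteq S_i$ of sizes $r_i^+$. Put $e_i=|R'\cap R_i|-r_i$, so that $|e_i|\le b$ and $\sum e_i=0$. The antisymmetric flow $\phi_{ik}=(e_i-e_k)/\tau$ satisfies $|\phi_{ik}|\le z$ and $\sum_k\phi_{ik}=e_i$. By integrality of flows, some integer-valued $\phi$ has the same properties. Let $S_i'$ consist of $R'\cap R_i$ and a share of $z-\phi_{ik}$ vertices from each $Z_{ik}$. This proves the claim.

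*Step 2: stages.* For each $i$, apply Lemma 9 twice to $(S_i,r_i^+)$, obtaining $(P_i,Y_i)$ and $(P_i',Y_i')$. Grow a pendant edge $y\hat y$ from every $y\in Y_i\cup Y_i'$. These vertices form *stage $i$*. Its *inputs* are $P_i\cup\{\hat y:y\in Y_i'\}$, and its *outputs* are $P_i'\cup\{\hat y:y\in Y_i\}$.

For any $S_i'$, the two matchings and the pendant edges partition the stage together with $S_i'$ into paths of length 2 from inputs to outputs. Add new disjoint paths of length 2 to the stages so that each has exactly $w$ inputs and $w$ outputs, where $b\le w=O(bj)$.

For each $i<\tau$, join outputs of stage $i$ to inputs of stage $i+1$ by disjoint short connections of length $2j-2$. Stop when fewer than $n/L^{10}$ remain on each side.

Let $x_1,\dots,x_q$ be all the inputs that received no connection. There are also $q$ such outputs. We have $w\le q\le w+\tau n/L^{10}$, and hence
$$(q-w)\tau\le w. \tag{2}$$
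For each $R'$, we obtain $q$ disjoint *segments* that cover exactly $R'\cup Z$, the stages and the connections. The segment from $x_i$ ends at an unconnected output. If it passes through $k_i$ stages, its length is $2j(k_i-1)+2$. Although the $k_i$ depend on $R'$, we always have
$$1\le k_i\le\tau,\qquad \sum_i k_i=w\tau. \tag{3}$$

*Step 3: the network.* Apply Lemma 8 with $k=q\ell$. In the resulting graph $H$, apply Lemma 3 with $d=2$ to a set $W_H$ of $500k$ vertices, obtaining $C$. Choose distinct *terminals* $o_1,\dots,o_q,y_1,\dots,y_q$ outside $W_H\cup C$.

In $H$, take $W_H\setminus C$ as the free set, with capacity 2 outside $C$ and 0 on $C$. This state is good, with 2 in place of $D$ and $k$ in place of $m$. By Lemma 4, any pairing of the terminals can therefore be realised by disjoint paths in $H$ of any prescribed lengths that are at least $\ell$ and have sum at most $2k$.

In $G$, join the $q$ unconnected outputs to $o_1,\dots,o_q$ by long connections of length $\ell$. Given $R'$, the segment from $x_i$ now leads to $o_{\pi(i)}$, for some permutation $\pi$. Join $o_{\pi(i)}$ to $y_i$ in $H$ by a path of length $\ell+2(\tau-k_i)$. This is possible because, by (2) and (3), these lengths sum to
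$$\Lambda=q\ell+2(q-w)\tau\le2k.$$
The resulting $x_i$–$y_i$ path in $G$ has length
$$2j(k_i-1)+2+\ell+j\bigl(\ell+2(\tau-k_i)\bigr)=2j(\tau-1)+2+(j+1)\ell\le h.$$
Neither this length nor $\Lambda$ depends on $R'$.

*Step 4: recursion.* Let $R^*$ be the set of non-terminal vertices of the subdivision of $H$. The paths leave exactly
$$r^*=|R^*|-(j\Lambda-q)$$
of these uncovered. So adding an $(R^*,r^*)$-absorber completes an $(R,r)$-absorber.

We have $|R^*|\ge k\ge|R|/L$, and
$$|R^*|=O(kj)=O(|R|j^2L/\tau)\le|R|/L^{a/10}.$$
The base case is therefore reached after at most $\lceil30/a\rceil$ reductions. Each reduction adds $q=O(|R|j/\tau)=o(n/L^2)$ pairs and takes $O(|R|j^2)=o(n)$ vertices. ∎

## 5. Proof of Proposition 7

Let $T$ be the tree or Hamilton cycle to be embedded, and let $\lambda$ be its number of leaves. Put $r=\lfloor|U_1|/4\rfloor$. We continue with the state of Section 4. A vertex of $T$ is *handled* once it is embedded or postponed.

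### 5.1 Installing an absorber

**Case 1: $\lambda\ge n/L^{1+a/3}$.** Apply Lemma 9 to $(U_1,r)$. The ports are the vertices of $P$ and one private neighbour of each vertex of $B$. Their number is $q=O(nj/L^{1+a})$. Call the vertices of $Y\cup B$ *reserved*.

By grouping the branches at a centroid, write $T$ as a union of two subtrees, each with at most $0.7n$ vertices, that share only one vertex. Let $F=T$, rooted at that vertex, and map the root to a fresh vertex.

One of the two subtrees contains at least half the leaves of $T$. It therefore contains at least $\lambda/(2\Delta)-1$ disjoint slots that avoid the root and consist of a leaf of $T$ and its parent. Also
$$q+\sqrt{qm_*}\le nL^{-1-a/2+o(1)}=o(\lambda).$$
So Lemma 6 partially embeds this subtree using every port.

**Case 2: $\lambda<n/L^{1+a/3}$.** Apply Lemma 10 to $(U_1,r)$. For each $b\in B_2$, add to the absorber the path of length 2 through $b$ and its private neighbours, with those neighbours as a new pair. Grow a path from one end of each pair, and move that end along it, so that all the lengths become $h$. There are $q\le2n/L^2$ pairs, so this takes $o(n)$ vertices. These pairs are the ports. Call all other vertices of the enlarged absorber *reserved*.

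Choose a path $Q$ of length $2\ell$ in $T$ all of whose vertices have degree 2. In a tree this is possible because more than $n-2\lambda$ vertices have degree 2, and they form fewer than $2\lambda$ paths. Let $F$ be the forest obtained by deleting the interior of $Q$.

If $T$ is a tree, then $F$ has two components, each containing a leaf of $T$. Assign a different component to each $b\in B_1$. Root it at a leaf of $T$, map that leaf to $b$, and map its neighbour to the private neighbour of $b$. Root any other component arbitrarily and map its root to a fresh vertex. This last rule also applies when $T$ is a cycle, where $B_1=\emptyset$ and $F$ is a path.

Use Lemma 5 to extend the embedded set to an initial set of size $\lfloor n/2\rfloor$. Deleting from $F$ the embedded vertices and those that do not have exactly one child removes $O(\lambda+1)$ vertices and leaves $O(\lambda+1)$ descending paths. The initial set meets each of these paths in a subpath. Since $(\lambda+1)h=o(n)$, it contains at least $n/(3h)$ disjoint path slots. Moreover
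$$q+\sqrt{qm_*}\le nL^{-3/2+o(1)}=o(n/h).$$
So Lemma 6 partially embeds this initial set using every port.

In both cases we have achieved the following.

> **(∗)** For every $r$-set $R'\subseteq U_1$, the postponed vertices can be mapped bijectively onto $R'$ together with the reserved vertices, preserving all edges inside filled slots.

No further vertices will be postponed. Call a vertex of $G$ *available* if it is neither used nor reserved. By (∗), from now on
$$\#\{\text{unhandled vertices of }T\}=\#\{\text{available vertices of }G\}-r. \tag{4}$$
It remains to embed the unhandled vertices so that only vertices of $U_1$ stay available.

### 5.2 Moving down the frame

Let $X'$ be the set of available vertices outside $W\cup U_1\cup\dots\cup U_s$. It includes the unneeded vertices from Section 4. We have $|X'|\le\varepsilon n+o(n)$, and all its vertices have capacity at least $D/2$. Also $|W|\ge n/4$.

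Enlarge the initial set by $\lfloor n/10\rfloor$ vertices using Lemma 5. Embed these by Lemma 6, with single-vertex slots and with $X'$ as the set of ports. The hypotheses hold when $\varepsilon$ is small.

For $i\ge2$, *closing level $i$* means the following two steps. At this point the free set $W$ is a subset of $U_i$.

1. By extension, embed all currently unhandled vertices of $T$ that have a handled neighbour. This includes any such vertices inside $Q$.
2. Continue to embed $F$ by extension, in the order of Lemma 5, until exactly $(2D+3)m_i$ free vertices remain. Call this remaining set $X_i$.

By (4), and since $|U_1|-r>2\ell$, the forest $F$ does not run out of vertices while we work outside $U_1$. Step 1 ensures that, after closing level $i$, every embedded vertex with an unhandled neighbour has its image in $U_i$.

Close level $s+1$. Then, for $i=s,s-1,\dots,1$, proceed as follows.

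* Pass to $\Gamma=G[U_i\cup U_{i+1}]$, with $m=m_i$, $W=U_i$ and $c\equiv D$. This state is good by (F3).
* Enlarge the initial set by $\lfloor|U_i|/2\rfloor$ vertices using Lemma 5. By (4) there are enough, also when $i=1$.
* Embed them by Lemma 6, with single-vertex slots and with $X_{i+1}$ as the set of ports.
* If $i\ge2$, close level $i$.

We check the hypotheses of Lemma 6. We have $|X_{i+1}|\le(2D+3)\varepsilon|U_i|$, $m_i\le\varepsilon|U_i|$ and $|U_i|\ge n/L^2$. So there are enough slots and enough free vertices when $\varepsilon$ is small. At each level the boundary is multiplied by at most $\Delta$ and increased by $O(L)$. As $s\le2\log L$, it stays at most $L^{O(1)}$. In particular there is also room for step 1 of each closing.

After the application with $i=1$, the available vertices are exactly those of $W\subseteq U_1$. Embed the rest of $F$ by extension. There is room because (4) gives $|W|\ge r\ge|U_1|/5$ throughout.

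In Case 2, a subpath of $Q$ remains. Each closing shortened it by at most one at each end, so its length lies in $[\ell,2\ell]$. Its ends have images in $U_1\cup U_2$ with positive capacity. Complete it by a connection from Lemma 4.

By (4), exactly $r$ vertices are now available, all in $U_1$. Property (∗) completes the embedding. ∎

## 6. Proof of Theorem 1

Fix a small $\varepsilon$ as in Proposition 7. We find $a>0$ such that whp every $G_t$ without isolated vertices has an $(\varepsilon,a)$-frame in which $B_1$ is the set of vertices of degree 1. Theorem 1 then follows from Proposition 7.

### 6.1 The coupling

Condition on the sizes $k_i=|K_i|$. Discard sets of size at most 1, and if finitely many sets remain, append infinitely many of size 2. All estimates below are uniform in the sizes.

Take independent uniform *draws* $\xi_1,\xi_2,\dots$ from $[n]$, and cut them into consecutive *blocks*. Block $i$ ends as soon as it contains $k_i$ distinct values. Its set of values is $K_i$. This gives the correct joint distribution.

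Within a block, make draws two at a time while at least two new values are still needed, and call two such draws a *couple*. Make the remaining draws singly. Whether the next two draws form a couple depends only on the past. So the couples are independent and uniform in $[n]^2$. Put
$$\nu=\lfloor nL/20\rfloor,\qquad n_-=\lfloor n(L-\log L)\rfloor,\qquad n_+=\lceil2nL\rceil.$$
Call two positions in $[n_++3]$ *close* if they differ by 1, 2 or 3. Let $G^+$ join distinct vertices that appear at close positions.

**Lemma 11.** Whp the following hold.

* **(R1)** The first $3\nu$ couples lie within the first $n_-$ draws.
* **(R2)** Some vertex is absent from the first $n_-$ draws. Every vertex appears more than 6000 times in the first $n_+$ draws.
* **(R3)** Any four consecutive draws among the first $n_++3$ include three distinct values. For any vertices $u,v$, possibly equal, at most 24 close pairs of positions carry the values $u,v$.
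* **(R4)** Every non-empty set $S$ with $|S|\le n/\sqrt L$ contains fewer than $|S|L^{2/3}$ of the first $3\nu$ couples.

*Proof.* (R1) Block $i$ has at least $\lfloor k_i/2\rfloor\ge k_i/3$ couples. Its number of single draws is at most the waiting time for its last new value. These waiting times are independent and geometric, with means $n/(n-k_i+1)\le k_i$ and variances at most $nk_i$. Take the shortest initial run of blocks with $\sum k_i\ge9\nu$. It has at least $3\nu$ couples, and $\sum k_i\le9\nu+n$. By Chebyshev's inequality it whp has at most $10\nu$ single draws. Finally, $6\nu+10\nu<n_-$.

(R2) The first assertion is the classical coupon-collector bound. The second fails with probability at most $n\cdot n^{-2+o(1)}$.

(R3) The first assertion fails with probability $O(nL\cdot n^{-2})$. The expected number of triples of disjoint close pairs carrying the same two values is $O(n^2(nL)^3n^{-6})=o(1)$. If there is no such triple, at most four positions meet all the close pairs carrying $u,v$. Each position lies in at most six close pairs.

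(R4) Put $x=|S|/n\le L^{-1/2}$ and $k=\lceil|S|L^{2/3}\rceil$. A given set fails with probability at most $(3e\nu x^2/k)^k\le(xL^{1/3})^k\le x^{k/3}$. There are at most $(e/x)^{|S|}$ sets of its size, so the union bound gives $o(1)$. ∎

Let $G'$ be the graph formed by the first $\nu_1$ couples, where $\nu_1$ is an independent Poisson variable with mean $\nu$. Then $G'$ is distributed as $G(n,p)$ with $p=1-e^{-2\nu/n^2}\sim L/(10n)$.

Since $pm_*\gg\log(n/m_*)$, Chernoff's inequality and a union bound show that whp the edge density inside every $m_*$-set, and between every two disjoint $m_*$-sets, lies in $[p/2,2p]$. Averaging over subsets gives (F1).

### 6.2 A chain of small expanders

Put
$$C_0=\lceil10/\varepsilon\rceil,\qquad d=32C_0^2,\qquad a=\frac1{4d},\qquad \mu=\left\lfloor\frac{n}{2C_0L^{1+a}}\right\rfloor.$$
Let $s$ be the largest integer with $2^sC_0\mu\le n/\sqrt L$, and put $m_i=2^i\mu$ for $1\le i\le s$. Then $s\le2\log L$ and $m_*\le m_s$.

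We select a sequence of $C_0m_s$ vertices. Accept the vertices $1,\dots,\mu$. Examine the others in order, exposing only their $G'$-edges to the vertices already accepted. Accept a vertex if it has at least $d$ such edges, and stop when the sequence is complete.

Whatever the history, the probability of acceptance is at least
$$\Pr(\mathrm{Bin}(\mu,p)\ge d)=\Omega((\mu p)^d)=\Omega(L^{-1/4}).$$
We need at most $n/\sqrt L$ vertices, so whp the sequence is completed. Let $V_i$ consist of its first $C_0m_i$ terms.

**Lemma 12.** Whp $G'[V_{i+1}]$ is $m_i$-joined for every $1\le i<s$.

*Proof.* Fix two disjoint sets of $m_i$ indices in $[2C_0m_i]$. The first $m_i/2$ indices of one of them all precede the last $m_i/2$ indices of the other. These later indices exceed $\mu$.

Given the history and its size, the neighbourhood of an accepted vertex among its predecessors is uniformly random. So each of the $m_i/2$ later vertices misses the $m_i/2$ earlier ones with conditional probability at most $(1-1/(4C_0))^d\le e^{-8C_0}$. The total failure probability is at most
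$$\sum_i3^{2C_0m_i}e^{-4C_0m_i}=o(1).\qquad∎$$

Put $U_1=V_1$, $U_i=V_i\setminus V_{i-1}$ for $2\le i\le s$, and $U_{s+1}=[n]\setminus V_s$. Each $G'[U_i\cup U_{i+1}]$ is $m_i$-joined. For $i=s$ this follows from (F1).

For $i=1,\dots,s$ in turn, apply Lemma 3 in $G'[U_i\cup U_{i+1}]$, with target $U_i$ and expansion factor $2D$. Delete the resulting set, of size less than $m_i$, from $U_i$ and $U_{i+1}$. Later steps do not change $U_i$. At the end, for all $i\le s$,
$$U_i\cup U_{i+1}\ \ (2D,m_i)\text{-expands into }U_i\text{ in }G',\qquad |U_i|\ge(C_0/2-2)m_i. \tag{5}$$
Also $|U_1|\le n/L^{1+a}$.

Let $W_0$ be the resulting set $U_{s+1}$, which has size $n-o(n)$. If the construction fails, put $W_0=[n]$. In either case $W_0$ is determined by $G'$.

### 6.3 The exceptional vertices

Among the couples after the first $\nu_1$, take the first $\nu$ whose first entry lies in $W_0$. Call the positions of their second entries *active*. Whp these couples are among the first $3\nu$. Given $\nu_1$, whether a position is active is determined by the earlier draws.

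Let $B$ be the set of vertices that appear fewer than $L/80$ times at active positions. Call a vertex *tiny* if it appears at most 6000 times in the first $n_-$ draws. By (R1), whp all tiny vertices lie in $B$.

**Lemma 13.** Whp:

* $|B|\le n/L^2$;
* every vertex has at most 80 vertices of $B$ within distance 2 in $G^+$;
* no tiny vertex is within distance 2 in $G^+$ of another vertex of $B$.

*Proof.* Let $\mathcal E$ be an event that prescribes the values at $f=O(1)$ fixed positions. For a fixed set $S$ of $O(1)$ vertices, and for fixed vertices $u\ne b$, we claim that
$$\Pr(\mathcal E,\ S\subseteq B)=O(n^{-f-|S|/80}), \tag{6}$$
$$\Pr(\mathcal E,\ b\in B,\ u\text{ tiny})\le n^{-f-1-1/80+o(1)}. \tag{7}$$

Assign a factor to each position. At a prescribed position, the factor is the indicator of the prescribed value. At any other position, it is $1/2$ if the position is active and carries a vertex of $S$, and 1 otherwise.

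The product of the conditional means of the factors, each given the past, is always at most
$$n^{-f}(1-|S|/2n)^{\nu-f}=O(n^{-f-|S|/40}).$$
The successive products of the factors, divided by the products of their conditional means, form a non-negative martingale. So the same bound holds for the expected product of the factors. On the event in (6), that product is at least $2^{-|S|L/80}\ge n^{-|S|/80}$. Markov's inequality gives (6).

For (7), take $S=\{b\}$, and also assign the factor $1/L$ to every unprescribed appearance of $u$ in the first $n_-$ draws. The bound on the expected product gains a factor $n^{-1+o(1)}$. When $u$ is tiny, the product itself decreases by a factor of at most $L^{6000}$. This gives (7).

By (6), $\mathbb E|B|=O(n^{79/80})$, which proves the first assertion. If one of the others fails, then $G^+$ contains a tree on $v\le163$ vertices that includes either 81 vertices of $B$, or a tiny vertex and another vertex of $B$.

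Witness each edge of this tree by a close pair of positions. The witnesses form a forest on the positions, since a cycle would give a closed trail in the tree. If this forest has $f$ positions and $g$ components, then $f-g=v-1$. There are $O(n^v(nL)^g)=n^{f+1+o(1)}$ choices of the tree and its witnesses. By (6) and (7), each occurs with probability at most $n^{-f-81/80+o(1)}$. The union bound completes the proof. ∎

### 6.4 Assembling the frame

Assume all the likely events above. None of them depends on $t$. Fix any $t$ for which $G_t$ has no isolated vertex. By (R2), the first $t$ blocks include the first $n_-$ draws. Hence $G'$, and every edge given by a couple with an active position, lies in
$$G^-:=G_t\cap G^+.$$

Consider an appearance of a vertex $v$ at a position at most $n_+$, in a block $i\le t$. It is close to positions of the same block carrying $\min(k_i-1,2)$ distinct other vertices. This is immediate if the block has at most four draws, and follows from (R3) otherwise.

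By (R3), a vertex with more than 6000 such appearances has more than 250 neighbours in $G^-$. This applies to every vertex that is not tiny. By (R2), it applies to all vertices if the first $t$ blocks reach position $n_+$. If they do not, the preceding observation covers every appearance in those blocks. In either case,
$$\deg_{G^-}(v)\ge\min(2,\deg_{G_t}(v))\qquad\text{for every }v.$$

Let $B_1$ be the set of vertices of degree 1 in $G_t$. They are tiny, so $B_1\subseteq B$. Put $B_2=B\setminus B_1$.

We choose private neighbours in $G^-$. Tiny vertices choose theirs arbitrarily. By Lemma 13, these lie outside $B$ and are not adjacent in $G^+$ to any other vertex of $B$. The other vertices of $B$ choose greedily. Each has more than 250 neighbours, of which at most 80 lie in $B$ and at most 160 have already been chosen.

Let $Z$ consist of $B$ and all private neighbours. Then $|Z|\le3n/L^2=o(m_1)$. By Lemma 13, every vertex has at most 240 neighbours in $Z$ in $G^+$. Delete $Z$ from $U_1,\dots,U_{s+1}$, and let $X$ be the set of vertices in neither $B$ nor any $U_i$.

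Properties (F1) and (F4) hold by construction. Property (F3) follows from (5), because $2D-240\ge D$ and $|U_i|\ge(C_0/2-3)m_i\ge2m_i/\varepsilon$.

It remains to check (F2). Clearly $|U_{s+1}|=n-o(n)$. A vertex outside $B$ appears at least $L/80$ times at active positions. By (R3), these couples give it at least
$$L/1920-241\ge L/2000$$
distinct neighbours in $U_{s+1}=W_0\setminus Z$.

Suppose a set $S$ outside $B$, with $|S|\le2m_*$, had fewer than $D|S|$ neighbours in $U_{s+1}$. Then $S$ and those neighbours would form a set of size at most $(D+1)|S|\le n/\sqrt L$ containing at least $|S|L/2000$ of the first $3\nu$ couples. This contradicts (R4).

So $G_t$ has the required frame, and Theorem 1 follows. ∎
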